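\documentclass{article}
\usepackage[english]{babel}
\usepackage{hyperref,amsmath,amssymb,amsthm,enumerate}

\title{The Exchange Term at Leading Order:\\ Hartree-Fock Dynamics for the Two-dimensional Electron Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\allowdisplaybreaks[1]

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Toe}{\mathsf{T}}
\newcommand{\gap}{\mathsf{d}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\nn}{\mathbf{n}}
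\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ev}[1]{\left\langle #1\right\rangle}
\newcounter{remarks}
\newenvironment{remarklist}{\medskip\noindent\textbf{Remarks.}\begin{enumerate}\setcounter{enumi}{\value{remarks}}}{\setcounter{remarks}{\value{enumi}}\end{enumerate}}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ electrons with spin on a two-dimensional torus, interacting through the Coulomb potential $|x|^{-1}$ without cutoff, in the coupled mean-field and semiclassical limit. In this system the force is not locally integrable and the exchange term acts at leading order. We prove that for arbitrary initial states of bounded energy per particle, and for all times, the Schr\"odinger dynamics converges along subsequences to a mixture of weak solutions of the Landau-Silin equation, a matrix-valued Vlasov equation with an exchange field. No regularity, entropy or factorization assumption is needed. For initial states near a Fermi sea, we derive the time-dependent Hartree-Fock equations in trace norm, with an algebraic rate, for as long as the Fermi sea stays regular. This is always the case for a short time, and for all times for a large class of spin textures. We also show that the Hartree equations, which omit the exchange term, make an error of order one. The proofs rest on a normal form for the many-body Hamiltonian which does not refer to the state.
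\end{abstract}

\textbf{MSC class:} 35Q40, 35Q83, 81V70, 82C10

\tableofcontents

\section{Introduction}
The Schr\"odinger equation for many interacting electrons cannot be solved in practice, and one replaces it by a nonlinear one-body equation. The standard choice is the system of time-dependent Hartree-Fock equations. It contains two mean-field terms. The direct term is the electrostatic potential of the charge density. The exchange term has no classical counterpart. Rigorous derivations of these equations meet two well-known obstacles. The Coulomb singularity is hard to control on time scales on which the interaction changes the motion. Moreover, in the usual scaling limits the exchange term is negligible at leading order, so that a derivation does not explain why one should keep it. In this article we overcome both obstacles for a standard model of condensed matter physics, the two-dimensional electron gas.

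Let $\TT^2=(\RR/2\pi\ZZ)^2$, $\eps=N^{-1/2}$ and $\hat p=-i\eps\nabla$. The one-particle space is $\mathfrak h=L^2(\TT^2;\mathbb C^2)$. The wave function $\psi^t\in\bigwedge^N\mathfrak h$ solves
\begin{equation}\label{Schr}
i\eps\partial_t\psi^t=H\psi^t,\qquad H=H^0+V=\sum_{j=1}^N\tfrac12\hat p_j^{\,2}+\frac1N\sum_{i<j}v(x_i-x_j),
\end{equation}
where
\begin{equation}\label{v}
v(x)=\sum_{k\in\ZZ^2\setminus\{0\}}\frac{e^{ik\cdot x}}{2\pi|k|}
\end{equation}
is the periodic version of $|x|^{-1}$ with a neutralizing background. The function $v$ is bounded below, and $H$ is self-adjoint with form domain $H^1$. The \emph{Hartree-Fock equations} for orthonormal $\varphi_1^t,\dots,\varphi_N^t\in\mathfrak h$ are
\begin{equation}\label{HF}
i\eps\partial_t\varphi_j^t=\tfrac12\hat p^{\,2}\varphi_j^t+\frac1N\sum_{k=1}^N\big(v*|\varphi_k^t|^2\big)\varphi_j^t-\frac1N\sum_{k=1}^N\big(v*(\varphi_k^{t*}\varphi_j^t)\big)\varphi_k^t .
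\end{equation}
The last sum is the exchange term. Without it, we call \eqref{HF} the \emph{Hartree equations}. Both systems are globally well-posed in $H^1$, since the nonlinearity is locally Lipschitz there and the energy is conserved. We want to compare $\psi^t$ with the Slater determinant $\bigwedge_j\varphi_j^t$.

\subsection{Regimes with Subleading Exchange Term}
In $d$ dimensions, the mean-field limit for $N$ fermions in a volume of order one comes with the semiclassical parameter $\eps=N^{-1/d}$. For $d=3$ and regular interactions, the Vlasov equation was derived in this limit in \cite{NS,Spohn}; see \cite{CS} for a recent result with magnetic fields. The Hartree-Fock dynamics was derived in \cite{EESY} for short times and in \cite{BPS} for all times, with extensions to mixed states \cite{BJPSS} and to extended systems \cite{FPS}. Petrat and Pickl \cite{PP} gave another proof, by counting the particles outside a Slater determinant.

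For singular interactions these methods need further restrictions. The Coulomb case is treated in \cite{PRSS}, under a regularity assumption on the Hartree-Fock solution at positive times. In \cite{CLS}, mixed states and potentials $|x|^{-a}$ with $a<1/2$ are covered, and stronger singularities are allowed with a cutoff. Other scaling limits, which in effect concern shorter times, are studied in \cite{PP,BBPPT,HMP}.

In all of these works the exchange term can be dropped at leading order. The introduction of \cite{PP} asks for a scaling limit in which it improves the approximation.

\subsection{The Two-dimensional Electron Gas}
Equation~\eqref{Schr} contains no artificial coupling constant. It arises from the unscaled Hamiltonian $-\frac12\sum_j\Delta_j+\sum_{i<j}v(x_i-x_j)$ on $\TT^2$ by multiplying with $\eps^2$ and measuring time in units of the time an electron needs to cross the torus. The same scaling governs the ground states of large quantum dots \cite{LSY}.

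For the potential $|x|^{-1}$ in $d$ dimensions, the exchange term has size $\eps^{d-1}$. This has to be compared with the factor $\eps$ in front of the time derivative. So the term disappears in the limit for $d=3$, but survives for $d=2$. Let $f^t(x,p)$ be the phase space density, a Hermitian $2\times2$ matrix with $0\le f^t\le1$. The formal limit of \eqref{HF} is
\begin{equation}\label{LS}
\partial_tf+p\cdot\nabla_xf-\nabla(v*\rho_f)\cdot\nabla_pf=i[X_f,f],
\end{equation}
where
\begin{equation}
\rho_f(x)=\int\tr f(x,p)\,\frac{dp}{(2\pi)^2},\qquad X_f(x,p)=\frac1{2\pi}\int\frac{f(x,p')}{|p-p'|}\,dp' .
\end{equation}
This is the weak-coupling form of the collisionless kinetic equation of Landau and Silin \cite{Landau,Silin}, and we call it the \emph{Landau-Silin equation}. Its right-hand side makes the spin of each electron precess in the exchange field of the others. This effect underlies the collective spin modes of two-dimensional electron liquids, see \cite{AM,DPU}.

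The scaling that keeps the exchange term also makes the problem critical. The force $\nabla v$ is a singular integral kernel, so every length scale between $\eps$ and $1$ can contribute at order one. At the interparticle distance $\eps$ there is no law of large numbers, since each electron has only a few neighbors. At a fixed time and in a general state, the interaction with these neighbors is not given by any mean-field expression. We show that it is given by the exchange term after averaging in time.

\subsection{Outline}
Section~\ref{sec:results} contains the main results. In Section~\ref{sec:method} we state the normal form on which they rest, introduce a relative energy and sketch the proofs. Sections~\ref{sec:prelim} to \ref{sec:nf} prove the normal form. The results for arbitrary initial data are proved in Section~\ref{sec:proofA}, and those for Fermi seas in Sections~\ref{sec:proofB} and \ref{sec:proofC}.

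\section{Main Results}\label{sec:results}
We denote by $\gamma_1^\psi$ the reduced one-particle density matrix of a normalized $\psi$, with $\tr\gamma_1^\psi=1$. To pass to phase space we use coherent states. Let $\zeta(u)=\cos(\pi u_1/2)\cos(\pi u_2/2)$ on $[-1,1]^2$ and $\zeta=0$ elsewhere. For $\sigma\in\eps\mathbb N$ and $z=(x,p)\in\TT^2\times\RR^2$ we set
\begin{equation}
u_z(y)=\frac{\eps}{2\pi\sigma}\sum_{r\in\eps\ZZ^2}\zeta\Big(\frac{r-p}\sigma\Big)e^{ir\cdot(y-x)/\eps},\qquad dz=\frac{dx\,dp}{(2\pi)^2}.
\end{equation}
Then $\|u_z\|=1$ and $N\int|u_z\rangle\langle u_z|\,dz=1$. Unless stated otherwise, $\sigma=\eps\lceil\eps^{-1/2}\rceil\approx\sqrt\eps$. Let $a_s(u)$ annihilate a particle with orbital $u$ and spin $s$. The \emph{Husimi field} and the \emph{Husimi function} are the $2\times2$ matrices
\begin{equation}
F_{ss'}(z)=a_{s'}^*(u_z)\,a_s(u_z),\qquad m_\psi(z)=\ev{\psi,F(z)\psi}.
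\end{equation}
We have $0\le m_\psi\le1$ and $\int\tr m_\psi\,dz=1$. For a matrix-valued test function $b$ we write $f(b)=\int\tr(bf)\,dz$, and in the same way we define the operator $F(b)$.

\subsection{Arbitrary Initial Data}
The nonlinearity of \eqref{LS}, tested against $b$, is $Q_b(f,f)$, where
\begin{align}\label{Q}
Q_b(f,g)&=-\int\tr(\nabla_pb\,f)\cdot(\nabla v*\rho_g)\,dz\nonumber\\
&\quad-\frac i{2\pi}\iint\tr\Big(\frac{b(x,p)-b(x,p')}{|p-p'|}\,f(x,p)\,g(x,p')\Big)dp'\,dz .
\end{align}
We call the two summands the direct and the exchange part. Convolution with $\nabla v$ is a multiple of the Riesz transform. Hence, with $\|f\|_*=\|\int|f|\,dp\|_{L^2(\TT^2)}$,
\begin{equation}\label{Qbound}
|Q_b(f,g)|\le C\|\nabla_pb\|_\infty\|f\|_*\|g\|_*,\qquad \|f\|_*^2\le Cf(|p|^2)\quad\text{if }0\le f\le1 .
\end{equation}
A \emph{weak solution} of \eqref{LS} on $[0,T]$ is a weakly-$*$ continuous curve $f^t\in L^\infty$ with $0\le f^t\le1$ and $\int_0^Tf^t(|p|^2)\,dt<\infty$, such that for all $b\in C_c^1$ and $t\le T$,
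\begin{equation}\label{weak}
f^t(b)=f^0(b)+\int_0^t\Big(f^\tau(p\cdot\nabla_xb)+Q_b(f^\tau,f^\tau)\Big)d\tau .
\end{equation}

\begin{theorem}\label{thm:A}
Let $T<\infty$. Let $\psi_N^t$ be normalized solutions to the Schr\"odinger equation \eqref{Schr} with $\sup_NN^{-1}\ev{\psi_N^0,H\psi_N^0}<\infty$. Then every subsequence has a further subsequence for which there is a probability measure $\mathbb P$ on the weak solutions of \eqref{LS} on $[0,T]$, such that
\begin{equation}\label{moments}
\lim_{N\to\infty}\ev{\psi_N^t,F(b_1)\cdots F(b_n)\psi_N^t}=\int f^t(b_1)\cdots f^t(b_n)\,d\mathbb P(f)
\end{equation}
for all $t\in[0,T]$, all $n$ and all continuous compactly supported $b_1,\dots,b_n$.
\end{theorem}

\noindent\emph{Proof.} See Section~\ref{sec:proofA}.

\begin{remarklist}
\item The energy bound is the only assumption. The initial states may be strongly correlated and may oscillate on all scales. Correlations survive in the limit only as classical randomness of the solution. In particular, no collision term and no defect term appears.
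\item The theorem includes the global existence of weak solutions. We do not know whether they are unique, which is the reason for passing to subsequences even if the initial data converge.
\end{remarklist}

\subsection{Initial Data Near a Fermi Sea}
Slater determinants correspond to projection-valued $f$. We describe such an $f$ as the negative spectral projection of a symbol $\kappa$, which plays the role of a local quasi-particle energy. We abbreviate
\begin{equation}
\Phi=v*\rho_f,\qquad \cL=\partial_t+p\cdot\nabla_x-\nabla\Phi\cdot\nabla_p-i[X_f,\,\cdot\,].
\end{equation}

\begin{definition}\label{def:regular}
A \emph{regular Fermi sea} on $[0,T]$ is a function $f=\one(\kappa<0)$ with $\int\rho_f\,dx=1$, where $\kappa$ is a locally Lipschitz function of $(t,x,p)$ with values in the Hermitian $2\times2$ matrices, $\cL\kappa=0$ almost everywhere, and for some $R\ge1$:
\begin{enumerate}[(i)]
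\item $\kappa\ge1/R$ for $|p|\ge R$;
\item for all $t,x$ and $s>0$, the set of $|p|\le R$ at which $\kappa$ has an eigenvalue in $[-s,s]$ has measure at most $Rs$.
\end{enumerate}
\end{definition}

A regular Fermi sea is a weak solution, and it conserves the energy $E(f)=\frac12f(|p|^2)+\frac12\int\rho_f\Phi\,dx$, see Lemma~\ref{lem:reg}. We measure the distance of an initial state from $f^0$ by
\begin{equation}
\Delta(\psi)=\|m_\psi-f^0\|_{L^1}+\big(N^{-1}\ev{\psi,H\psi}-E(f^0)\big)_+ .
\end{equation}

\begin{theorem}\label{thm:B}
Let $f$ be a regular Fermi sea on $[0,T]$. Then there are $C,c>0$, depending only on $f$ and $T$, such that the following holds for all $N$. Let $\psi^t$ be a normalized $H^1$ solution to the Schr\"odinger equation \eqref{Schr}, and let $\varphi_1^t,\dots,\varphi_N^t$ be an orthonormal $H^1$ solution to the Hartree-Fock equations \eqref{HF}. Then for all $t\in[0,T]$,
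\begin{align}
\|m_{\psi^t}-f^t\|_{L^1}&\le C\big(\Delta(\psi^0)+N^{-1}\big)^c,\label{B1}\\
\Big\|\gamma_1^{\psi^t}-\gamma_1^{\bigwedge\varphi_j^t}\Big\|_{\tr}&\le C\Big(\Delta(\psi^0)+\Delta\big({\textstyle\bigwedge}\varphi_j^0\big)+N^{-1}\Big)^c .\label{B2}
\end{align}
\end{theorem}

\noindent\emph{Proof.} See Section~\ref{sec:proofB}.

\medskip
The next statement reduces the hypotheses to conditions on the initial data. We denote the Pauli matrices by $\vec\tau$.

\begin{proposition}\label{pro:exist}
Let $\kappa_\pm^0\in C^2(\TT^2\times\RR^2;\RR)$ satisfy $\kappa_\pm^0\ge1$ for large $|p|$ and $\nabla_p\kappa_\pm^0\ne0$ on $\{\kappa_\pm^0=0\}$. Let $\nn^0:\TT^2\times\RR^2\to S^2$ be Lipschitz. Set
\begin{equation}\label{data}
f^0=\sum_\pm\one(\kappa_\pm^0<0)\,\tfrac12(1\pm\nn^0\cdot\vec\tau),
\end{equation}
and assume $\int\rho_{f^0}\,dx=1$. Then
\begin{enumerate}[(a)]
\item for some $T>0$ there is a regular Fermi sea on $[0,T]$ with initial value $f^0$, and $T$ can be taken arbitrarily large if $\kappa_\pm^0$ do not depend on $x$;
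\item there are Slater determinants $\psi_N^0$ with $\Delta(\psi_N^0)\le CN^{-c}$.
\end{enumerate}
\end{proposition}

\begin{corollary}\label{cor:fail}
There are $c,t_0>0$ and initial states $\psi_N^0=\bigwedge\varphi_j^0$ with the following property. Let $\varphi_j^t$ and $\tilde\varphi_j^t$ solve the Hartree-Fock and the Hartree equations with initial data $\varphi_j^0$. Then
\begin{align}
\lim_{N\to\infty}\Big\|\gamma_1^{\psi_N^t}-\gamma_1^{\bigwedge\varphi_j^t}\Big\|_{\tr}&=0&&\text{for all }t\ge0,\\
\liminf_{N\to\infty}\Big\|\gamma_1^{\psi_N^t}-\gamma_1^{\bigwedge\tilde\varphi_j^t}\Big\|_{\tr}&\ge ct&&\text{for }0\le t\le t_0 .
\end{align}
\end{corollary}

\noindent\emph{Proofs.} See Section~\ref{sec:proofC}.

\begin{remarklist}
\item Corollary~\ref{cor:fail} answers the question from \cite{PP}. In this scaling limit the approximation is asymptotically exact with the exchange term and fails without it.
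\item We assume nothing about the Hartree-Fock solution at positive times, and we use no semiclassical commutator bounds as in \cite{BPS,PP,PRSS}. Regularity is required only of the $N$-independent limit $f$.
\item In the global case of Proposition~\ref{pro:exist}(a), the spin texture $\nn^0(x,p)$ is an arbitrary Lipschitz function. For general $\kappa_\pm^0$ we do not claim global regularity. After the Fermi sea has ceased to be regular, only Theorem~\ref{thm:A} applies.
\item The exponent $c$ from our proof is small and decays exponentially in $T$. We do not expect it to be optimal.
\end{remarklist}

\section{Exposition of the Method}\label{sec:method}
For an operator $A$ on $\mathfrak h$ we write $\Gamma(A)=N^{-1}\sum_jA_j$. We set $\|\psi\|_+^2=\ev{\psi,(1+\Gamma(\hat p^{\,2}))\psi}$. Since $V\ge-CN$, energy conservation gives
\begin{equation}\label{apriori}
\|\psi^t\|_+^2\le C+2N^{-1}\ev{\psi^0,H\psi^0},
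\end{equation}
both for normalized solutions of \eqref{Schr} and for $\psi^t=\bigwedge\varphi_j^t$ given by \eqref{HF}. We fix a smooth radial cutoff $0\le\phi\le1$ with $\phi(u)=1$ for $|u|\le1$ and $\phi(u)=0$ for $|u|\ge2$. For $K\ge1$, let $J$ be the operator which multiplies the $k$-th Fourier coefficient in $x$ by $\phi(k/K)$. Thus $JF$ is the Husimi field averaged over distances $1/K$.

\subsection{The Normal Form}
\begin{definition}
A test function is \emph{of size $L$} if $b=\sum_{|k|\le L}e^{ik\cdot x}b_k(p)$, where the $b_k$ are supported in $|p|\le L$ and $\|b_k\|_{C^{12}}\le L$. We then set $\Op b=\sum_ke^{ik\cdot x}b_k(\hat p)$.
\end{definition}

The following theorem says that the weak form \eqref{weak} holds as an operator identity, after a small correction of the observable.

\begin{theorem}\label{thm:NF}
There are absolute constants $a\ge10$, $a'\ge10a$ and $C$ such that for $L\ge C$, $K=L^a$ and $N\ge L^{a'}$ there is a linear map $b\mapsto S_b$ with the following properties for all $b$ of size $L$.
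\begin{enumerate}[(a)]
\item The operators $S_b$ and $S_b^*$ have norm at most $C/L$, with respect to both $\|\cdot\|$ and $\|\cdot\|_+$.
\item In the sense of forms,
\begin{equation}\label{NF}
\frac i\eps\big[H,\Gamma(\Op b)-S_b\big]=F(p\cdot\nabla_xb)+Q_b(JF,JF)+R_b,
\end{equation}
where $|\ev{\psi',R_b\psi}|\le CL^{-1}\|\psi'\|_+\|\psi\|_+$.
\item If $\psi^t$ is a normalized solution of \eqref{Schr}, or the Slater determinant of a solution of \eqref{HF}, then the expectations in $\psi^t$ satisfy
\begin{equation}\label{NFt}
\Big|\frac d{dt}\ev{\Gamma(\Op b)-S_b}-\ev{F(p\cdot\nabla_xb)+Q_b(JF,JF)}\Big|\le\frac CL\|\psi^t\|_+^2 .
\end{equation}
\end{enumerate}
\end{theorem}

\noindent\emph{Proof.} See Section~\ref{sec:nf}.

\subsection{The Relative Energy and Density Matrices}\label{sec:relen}
Let $f$ be a regular Fermi sea. We enlarge $R$ so that $R^2\ge4\|\Phi\|_\infty$, and define
\begin{equation}\label{defb}
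b=\phi\Big(\frac p{2R}\Big)\Big(\kappa-\tfrac12|p|^2-\Phi\Big),\qquad \tilde\kappa=\tfrac12|p|^2+\Phi+b .
\end{equation}
Then $\tilde\kappa=\kappa$ for $|p|\le2R$ and $\tilde\kappa\ge c|p|^2$ for $|p|\ge R$. In particular $f=\one(\tilde\kappa<0)$, and $b$ commutes with $f$. Let $\gap(z)$ be the smallest modulus of an eigenvalue of $\tilde\kappa(z)$. For a normalized $\psi$ with Husimi function $m$ we define, at each time,
\begin{equation}
\nu=\tr\big((1-f)m+f(1-m)\big),\qquad D=\int\gap\,\nu\,dz,
\end{equation}
and the \emph{relative energy}
\begin{equation}\label{defE}
\cE=N^{-1}\ev{\psi,H\psi}-E(f)+(m-f)(b).
\end{equation}
The function $0\le\nu\le2$ is the density of particles outside the sea plus the density of holes inside it. So $\int\nu\,dz$ is a phase space version of the counting functional of \cite{PP}, and $D$ weights each excitation with its energy.

\begin{lemma}\label{lem:coer}
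Let $\psi$ be normalized and let $\psi'$ be a Slater determinant. With constants depending on $f$ and on an upper bound for $\|\psi\|_+$,
\begin{gather}
D\le\cE+CN^{-c},\qquad\|m_\psi-f\|_{L^1}\le CD^{1/4},\label{coer}\\
\big\|\gamma_1^\psi-\gamma_1^{\psi'}\big\|_{\tr}^4\le C\big(\|m_\psi-f\|_{L^1}+\|m_{\psi'}-f\|_{L^1}\big).\label{trace}
\end{gather}
\end{lemma}

\noindent\emph{Proof.} See Section~\ref{sec:proofB}.

\begin{remarklist}
\item A ground state of $H+NF(b^0)$ minimizes $\cE$ at time zero. For the data \eqref{data}, Lemma~\ref{lem:coer} and Proposition~\ref{pro:exist}(b) then show that it satisfies $\Delta\le CN^{-c}$. So Theorem~\ref{thm:B} also applies to exact interacting ground states, after the external field $b^0$ has been switched off.
\end{remarklist}

\subsection{Sketch of Proof}
The commutator of $V$ with a one-body observable is a sum over processes in which two electrons with momenta $p,p'$ are scattered to approximately $p+q$ and $p'-q$. Since the electrons are identical, the momentum transfer can equally be read as $q'=q+p-p'$. The kinetic energy changes by $\Omega\approx q\cdot q'$. We distinguish three kinds of processes.

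If $q$ or $q'$ is at most $K\eps$, the process is a product of two macroscopic one-body operators. These terms give the direct and the exchange part of $Q_b(JF,JF)$.

If $|\Omega|\gg\eps$, the term oscillates rapidly under the free evolution. It can be written as $\frac i\eps[H^0,S_b]$ with small $S_b$. Lemma~\ref{lem:comm} allows us to replace $H^0$ by $H$, using only the kinetic energy bound.

The remaining processes are nearly resonant, and we show that they are small in operator norm. For small $q$ or $q'$ this is an operator version of velocity averaging \cite{GLPS}, see Lemma~\ref{lem:forward}. For collisions with large angles, see Lemma~\ref{lem:coll}. There we bound a cubic fermionic operator by its anticommutator, an idea of Bell \cite{Bell} which was developed in \cite{CHN,Chr}. That the free evolution destroys correlations goes back to Lanford and Robinson \cite{LR}, who considered states with decaying correlations. We need a form of this effect which holds in every state.

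Theorem~\ref{thm:A} follows because macroscopic observables commute in the limit. For Theorem~\ref{thm:B} we differentiate $\cE$, in the spirit of the relative entropy and modulated energy methods \cite{Yau,Brenier,Serfaty}; see \cite{LewinSabin} for relative energies of Fermi seas. The terms linear in $F-f$ cancel, up to harmless errors, because $\cL\kappa=0$. The quadratic terms are bounded by $D\log(1/D)$, which suffices for a Gronwall argument.

\section{Notation and Preliminaries}\label{sec:prelim}
In Sections~\ref{sec:prelim} to \ref{sec:nf}, $C$ and $c$ are absolute positive constants, $\psi$ is normalized and $\ev{Y}=\ev{\psi,Y\psi}$. Sums over momenta run over $\eps\ZZ^2$. We write $e_q(x)=e^{iq\cdot x/\eps}$, $\hat q=q/|q|$ for $q\neq0$, and $a_{p,s}=a_s(e_p/2\pi)$. The annihilation operator at the point $y$ is $a_y$. Here the spin is suppressed, and integrals over $y$ include the sum over spins.

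For a finitely supported function $\theta$ of the momentum, the field $c(x)=\eps\sum_p\theta(p)e_p(x)a_{p,s}$ has norm $\|\theta\|_2=(\eps^2\sum_p|\theta(p)|^2)^{1/2}$. Let $Y_q$ be the Fourier coefficients in $x$ of a product of $n$ such fields or their adjoints. Then Parseval's identity gives
\begin{equation}\label{Bessel}
\sum_q\|Y_q\psi\|^2\le\prod_{j=1}^n\|\theta_j\|_2^2,\qquad\sum_q\|Y_q^*\psi\|^2\le\prod_{j=1}^n\|\theta_j\|_2^2 .
\end{equation}

We have $F(b)=\Gamma(\Toe(b))$ with $\Toe(b)=N\int|u_z\rangle\langle u_z|\otimes b(z)\,dz$. A direct computation shows
\begin{equation}\label{Toe}
\Toe(e_qg)=e_q\,g_q(\hat p),\qquad g_q(r)=\int g(r-\sigma u)\,\zeta(u+q/\sigma)\,\zeta(u)\,du,
\end{equation}
for functions $g$ of $p$. In particular $\Toe(|p|^2)=\hat p^{\,2}+c\sigma^2$, and
\begin{equation}\label{comp}
\|\Toe(e_qg)-e_q\,g(\hat p)\|\le C\big(\sigma+|q|/\sigma\big)\|g\|_{C^1}.
\end{equation}
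The same bound holds for $|\ev{u_z,e_qg(\hat p)u_z}-e_q(x)g(p)|$.

For $M\ge1$ we split $v=v_M^<+v_M^>$, where $v_M^<$ is obtained by inserting $\phi(\eps k/M)$ into \eqref{v}. We split $V=V_M^<+V_M^>$ accordingly. The inverse Fourier transform of $(1-\phi(k))/|k|$ on $\RR^2$ is $O(|x|^{-1})$ and decays rapidly. So Poisson summation gives
\begin{equation}\label{vshort}
|v_M^>(x)|\le C|x|^{-1}\big(1+M|x|/\eps\big)^{-4},\qquad\|v_M^>\|_{L^1}\le C\eps/M .
\end{equation}

\begin{lemma}\label{lem:dens}
Let $R,\ell,M\ge1$, and let $0\le\theta\le1$ be a function of $\hat p$. Then
\begin{align}
\int\Big\|\int_{|p|>R}\tr F(x,p)\,dp\ \psi\Big\|^2dx&\le C\int_{|p|>R}|p|^2\tr m_\psi\,dz,\label{densa}\\
\sum_{|q|\le\ell}\|\Gamma(\theta e_q\theta)\psi\|^2&\le C\ev{\Gamma\big(\theta^2(\hat p^{\,2}+\ell^2)\big)},\label{densb}\\
\Big\langle\sum_{i\ne j}|v_M^>(x_i-x_j)|\Big\rangle&\le CN\eps^{-1}\|\psi\|_+^2 .\label{densc}
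\end{align}
\end{lemma}

\begin{proof}
For any width $\sigma$, let $n(x,p)=\sum_sa_s^*(\theta u_z)a_s(\theta u_z)$, so that $0\le n\le2$. Fix $x$ and write $n,n'$ for the values at $p,p'$. If $|p-p'|\ge3\sigma$, these operators commute, and $\ev{nn'}\le2\min(\ev n,\ev{n'})$. In all cases $|\ev{nn'}|\le\ev n+\ev{n'}$. We assign each distant pair to its larger momentum and get, for measurable $I\subset\RR^2$,
\begin{equation}\label{nn}
\Big\|\int_In(x,p)\,dp\ \psi\Big\|^2\le C\int_I(|p|^2+\sigma^2)\ev{n(x,p)}dp .
\end{equation}
This proves \eqref{densa}. For \eqref{densb} take $I=\RR^2$, and take $\sigma$ comparable to $\ell$ and so large that $Z_q=\int\zeta(u+q/\sigma)\zeta(u)\,du\ge\frac12$ for $|q|\le\ell$. By \eqref{Toe}, $\int e_q(x)n(z)\,dz=Z_q\Gamma(\theta e_q\theta)$. Now integrate \eqref{nn} over $x$ and use Parseval's identity.

For \eqref{densc} it suffices, by \eqref{vshort} and a dyadic summation, to show for $r\in2^\ZZ$ that
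\begin{equation}\label{pairs}
\iint_{|y-y'|\le r\eps}\|a_{y'}a_y\psi\|^2\,dy\,dy'\le CNr^2\log^2(2+1/r)\|\psi\|_+^2 .
\end{equation}
The indicator function of $|y|\le r\eps$ is majorized by a trigonometric polynomial $\sum_{|q|\le1/r}c_qe_q$ with $0\le c_q\le Cr^2\eps^2$. Let $a_y^\theta=(2\pi)^{-1}\sum_p\theta(p)e_p(y)a_p$. The term produced by reordering the operators is non-positive, so
\[
\iint_{|y-y'|\le r\eps}\|a^\theta_{y'}a^\theta_y\psi\|^2\,dy\,dy'\le CNr^2\sum_{|q|\le1/r}\|\Gamma(\theta e_q\theta)\psi\|^2 .
\]
For $r\ge1$ we take $\theta=1$, and \eqref{pairs} follows from \eqref{densb}. For $r=2^{-j_0}<1$ we take $\theta=\one(|p|>1/r)$, and the right-hand side is again at most $CNr^2\|\psi\|_+^2$. Decompose $a_y-a_y^\theta=\sum_{j=0}^{j_0}a_y^{j}$ into the parts with $|p|\le1$ and $2^{j-1}<|p|\le2^j$. Let $a_y^{\ge j}$ and $a_y^{>j}$ include all higher momenta. Then
\[
a_{y'}a_y-a^\theta_{y'}a^\theta_y=\sum_{j=0}^{j_0}\big(a_{y'}^ja_y^{\ge j}-a_y^ja_{y'}^{>j}\big).
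\]
We have $\|a_y^j\|^2\le C4^jN$ and $\int\|a_y^{\ge j}\psi\|^2dy\le C4^{-j}N\|\psi\|_+^2$. So each summand, applied to $\psi$, has squared $L^2$ norm at most $CNr^2\|\psi\|_+^2$ on $|y-y'|\le r\eps$. This proves \eqref{pairs}.
\end{proof}

\section{Estimates for Two-body Operators}\label{sec:quartic}
Fix spins $s_1,\dots,s_4$ and $\xi\in\eps\ZZ^2$ with $|\xi|\le1$. For a kernel $w$ on $\RR^6$ let
\begin{equation}\label{W}
W(w)=W_\xi(w)=N^{-2}\sum_{q,p,p'}w(q,p,p')\,a^*_{p+q+\xi,s_1}a^*_{p'-q,s_2}a_{p',s_3}a_{p,s_4}.
\end{equation}
We also call the four momenta $p_1,\dots,p_4$, from left to right. Then
\begin{equation}\label{Omega}
[H^0,W(w)]=W(\Omega w),
\end{equation}
where
\[
\Omega=\tfrac12(p_1^2+p_2^2-p_3^2-p_4^2)=q\cdot(q+p-p')+\xi\cdot(p+q+\xi/2).
\]
We say that $w$ has \emph{range} $\Lambda\ge1$ if it is supported in $|q|,|p|,|p'|\le\Lambda$. We write $w=\int\hat w(y_0,y_1,y_2)e^{i(y_0\cdot q+y_1\cdot p+y_2\cdot p')}dy$ and set
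\begin{equation}
\|w\|_\flat=\int|\hat w(y)|\,(1+|y_1|+|y_2|)\,dy .
\end{equation}
For kernels of range $\Lambda$ we have $\|w\|_\flat\le C\Lambda^6\|w\|_{C^8}$. The norm is invariant under dilations of $q$, since no weight is attached to $y_0$.

We repeatedly use the following reduction. If $w$ has range $\Lambda$, we may insert the cutoffs $\one(|p_j|\le C\Lambda)$ into \eqref{W} and then expand $w$ into exponentials. Each exponential factorizes in $p_2,p_3,p_4$. So $W(w)$ is a superposition, with total weight at most $\|w\|_\flat$, of Fourier coefficients of products of four fields as in \eqref{Bessel}, each of norm at most $C\Lambda$. In particular,
\begin{equation}\label{Wnorm}
\|W(w)\|\le C\Lambda^4\|w\|_\flat .
\end{equation}

\subsection{Commutators with the Interaction}
\begin{lemma}\label{lem:comm}
Let $Y=W(w)$ with $w$ of range $\Lambda$, and $B=\Lambda^4\|w\|_\flat$.
\begin{enumerate}[(a)]
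\item For $M\ge1$, $|\ev{[V_M^>,Y]}|\le CB\eps M^{-1/2}\|\psi\|_+$. The same holds for $Y=\Gamma(e_\xi g(\hat p))$ with $g$ supported in $|p|\le\Lambda$ and $B=\Lambda^4\|g\|_\infty$.
\item $|\ev{[V,Y]}|\le CB\eps\|\psi\|_+$.
\item If $\psi$ is a Slater determinant and $h$ is its mean-field operator, i.e., the direct minus the exchange term in \eqref{HF}, then $|\langle[\sum_jh_j,Y]\rangle|\le CB\eps\|\psi\|_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Taking the commutator with $a_y$ replaces one creation operator in $Y$ by a phase, which factorizes in the remaining momenta. The reduction above therefore gives, for both kinds of $Y$ and for their adjoints,
\begin{equation}\label{contr}
\|[a_y,Y]\|\le CB\eps,\qquad\|\{a_{y'},[a_y,Y]\}\|\le CB .
\end{equation}
Let $P=a_{y'}a_y$. From $[P,Y]=\{a_{y'},[a_y,Y]\}-[a_y,Y]a_{y'}+[a_{y'},Y]a_y$ we get
\[
\|[P,Y]\psi\|\le CB\big(1+\eps\|a_y\psi\|+\eps\|a_{y'}\psi\|\big).
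\]
With $U=N^{-1}|v_M^>|$ it follows that $\iint U(y-y')\|[P,Y]\psi\|^2\le CB^2\|U\|_{L^1}\le CB^2\eps^3/M$. By \eqref{densc}, $\iint U(y-y')\|P\psi\|^2\le C\eps^{-1}\|\psi\|_+^2$. Now $V_M^>=\frac1{2N}\iint v_M^>(y-y')P^*P$ and $[P^*P,Y]=P^*[P,Y]-[P,Y^*]^*P$. Cauchy-Schwarz gives (a).

(b) By (a) it remains to treat $V_1^<$. Up to a constant, it equals $\frac{N\eps}{4\pi}\sum_{r\ne0}\frac{\phi(r)}{|r|}\Gamma(e_r)\Gamma(e_{-r})$. Hence
\begin{equation}\label{longcomm}
[V_1^<,Y]=\frac\eps{4\pi}\sum_{r\ne0}\frac{\phi(r)}{|r|}\big(\Gamma(e_{-r})Y_r+Y_r\Gamma(e_{-r})\big),\qquad Y_r=N[\Gamma(e_r),Y].
\end{equation}
We compute $Y_r=W_{\xi+r}(w_r)$ with
\[
w_r=w(q,p,p')-w(q,p+r,p')+w(q+r,p,p')-w(q+r,p,p'+r).
\]
So $|\hat w_r(y)|\le|r|(|y_1|+|y_2|)|\hat w(y)|$. By Minkowski's inequality and \eqref{Bessel},
\[
\sum_{0<|r|\le2}|r|^{-2}\big(\|Y_r\psi\|^2+\|Y_r^*\psi\|^2\big)\le CB^2 .
\]
Cauchy-Schwarz in \eqref{longcomm}, together with \eqref{densb}, proves (b).

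(c) We split $h$ according to $v=v_1^<+v_1^>$. The direct term of $v_1^<$ gives \eqref{longcomm} with $\Gamma(e_{-r})$ replaced by its expectation, and is bounded in the same way. The exchange term of $v_1^<$ is a one-body operator of norm at most $CN^{-1}\sum_{0<|r|\le2}\eps/|r|\le C\eps$. By the Leibniz rule for the four fields, it contributes at most $CB\eps$.

For $v_1^>$, let $\gamma=N\gamma_1^\psi$ and let $\varrho$ be its density. Then $|\gamma(y,y')|^2\le\varrho(y)\varrho(y')$, and \eqref{contr} gives $|\langle[a_y^*a_{y'},Y]\rangle|\le CB\eps(\varrho(y)^{1/2}+\varrho(y')^{1/2})$. So the direct and the exchange term contribute at most
\[
CB\eps\iint U(y-y')\varrho(y')\varrho(y)^{1/2}\,dy\,dy'\le CB\eps^4N^{1/2}\|\varrho\|_{L^2}.
\]
The Lieb-Thirring inequality $\int\varrho^2\le C\tr(1-\Delta)\gamma$ for $0\le\gamma\le1$ (see \cite{LiebSeiringer}; it carries over to $\TT^2$ by a partition of unity) gives $\|\varrho\|_{L^2}\le CN\|\psi\|_+$. This proves (c).
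\end{proof}

\subsection{Small Momentum Transfer}
\begin{lemma}\label{lem:forward}
Let $K\ge1$, $K\eps\le\eta\le1$ and $4\Lambda|\xi|\le\eta K\eps$. Let $w$ have range $\Lambda$, be supported in $K\eps\le|q|\le2\eta$, and satisfy $|\partial_q^\alpha\partial_{p,p'}^{\alpha'}w|\le B|q|^{-|\alpha|}$ for $|\alpha|+|\alpha'|\le8$. Then $w=w^{\rm res}+\Omega w'$, where both parts depend linearly on $w$, have range $\Lambda$, and satisfy
\begin{equation}
\|W(w^{\rm res})\|\le CB\Lambda^3\eta,\qquad\eps\|w'\|_\flat\le CB(\Lambda/\eta)^CK^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
Set $w^{\rm res}=w\,\phi(\hat q\cdot(p-p')/8\eta)$. On the support of $w-w^{\rm res}$ we have $|\Omega|\ge(8\eta-2\eta-\eta)|q|$. Decompose $w'=(w-w^{\rm res})/\Omega$ smoothly into dyadic pieces with $|q|\approx\lambda\ge cK\eps$. After rescaling $q$ by $\lambda$, each piece has $C^8$ norm at most $CB(\Lambda/\eta)^C\lambda^{-1}$. Summing over $\lambda$ gives the bound on $w'$.

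In $W(w^{\rm res})$ we reorder the operators as $(a_{p_1}^*a_{p_4})(a_{p_2}^*a_{p_3})$. For each $q$ this produces an error $N^{-1}\Gamma(A)$ with $\|A\|\le B$, so the total error is at most $CB\eta^2$. Next we partition $\RR^2$ into squares of side $\eta$. For fixed $q$ and two squares $I,I'$, we expand $w^{\rm res}$ on $I\times I'$ into a Fourier series of period $2\pi\eta$, after a smooth cutoff. The coefficient with index $(j,j')\in\ZZ^4$ is at most $CB(1+|j|+|j'|)^{-8}$, uniformly in $q,I,I'$.

It thus suffices to bound, for fixed $(j,j')$, the sum of $|\langle Y_{q,I}Y'_{q,I'}\rangle|$ over all $q,I,I'$ that meet the support, where
\[
Y_{q,I}=\frac1N\sum_{p\in I}e^{ij\cdot p/\eta}a^*_{p+q+\xi,s_1}a_{p,s_4},\qquad Y'_{q,I'}=\frac1N\sum_{p'\in I'}e^{ij'\cdot p'/\eta}a^*_{p'-q,s_2}a_{p',s_3}.
\]
For fixed $q$, each square is paired with at most $C\Lambda/\eta$ others, since they lie in a strip of width $C\eta$. All momenta in $Y_{q,I}$ are within distance $3\eta$ of $I$. So \eqref{Bessel} gives $\sum_{|q|\le2\eta}\|Y_{q,I}^*\psi\|^2\le C\eta^4$, and likewise for $Y'_{q,I'}\psi$. There are at most $C(\Lambda/\eta)^2$ squares. With $2|\ev{YY'}|\le\|Y^*\psi\|^2+\|Y'\psi\|^2$, the sum is at most $C(\Lambda/\eta)^3\eta^4$.
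\end{proof}

\subsection{Resonant Collisions}
We use the following inequality. If $G=\sum A_{klm}\,a_m^*a_la_k$ is a finite sum over orthonormal modes, then
\begin{equation}\label{Bell}
\|G\psi\|^2\le\ev{\{G^*,G\}}\le\sum_k\|\{a_k,G\}\psi\|^2+\sum_k\|\{a_k^*,G\}^*\psi\|^2 .
\end{equation}
It follows from the identity for $\{G^*,G\}$ in \cite[Section~2]{Chr}. For $A$ antisymmetric in $k,l$, that identity states that the right-hand side exceeds the middle expression by $2\sum_{k,l}\|\sum_m\overline{A_{klm}}\,a_m\psi\|^2$.

\begin{lemma}\label{lem:coll}
Let $2|\xi|\le\eta\le1$ and $\eps\le\delta\le1$. Let $w$ have range $\Lambda$ and be supported where $|q|\ge\eta$ and $|q+p-p'|\ge\eta$. Then
\begin{equation}
\big\|W\big(w\,\phi(\Omega/\delta)\big)\big\|\le C\Lambda^3(\delta/\eta)^{1/2}\|w\|_\flat .
\end{equation}
\end{lemma}

\begin{proof}
Write the operator as $N^{-1}\sum_{p_1}a^*_{p_1,s_1}G_{p_1}$ with cubic $G_{p_1}$. By Cauchy-Schwarz and \eqref{Bell}, its expectation has squared modulus at most
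\begin{equation}\label{three}
N^{-1}\sum_{p_1}\|G_{p_1}\psi\|^2\le C\sum_{j=2}^4N^{-1}\sum_{p_1,p_j}\|Y^\#_{p_1,p_j}\psi\|^2 .
\end{equation}
Here $Y_{p_1,p_j}$ is the quadratic operator obtained from $G_{p_1}$ by fixing $p_j$ and deleting the corresponding factor, and $Y^\#$ stands for $Y$ or $Y^*$.

For $j=2$ let $r=p_1+p_2$ and $\omega=\frac12(p_1^2+p_2^2)=|p_1-r/2|^2+r^2/4$. For $j=3,4$ let $r=p_1-p_j$ and $\omega=\frac12(p_1^2-p_j^2)=p_1\cdot r-r^2/2$. In the latter case only $|r|\ge\eta/2$ contributes, by the support assumption. For fixed $r$, the set of $p_1$ for which $\omega$ lies in a given interval of length $\delta$ is an annulus of area at most $\pi\delta$, or a strip of width at most $2\delta/\eta$. So it contains at most $\vartheta N$ lattice points with $|p_1|\le C\Lambda$, where $\vartheta=C\Lambda\delta/\eta$.

By Minkowski's inequality we may replace $w$ by an exponential with cutoffs, keeping the restriction on $r$. We insert $\phi(\Omega/\delta)=\int\hat\phi(\tau)e^{i\tau\Omega/\delta}d\tau$. Then, up to a phase,
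\[
Y^\#_{p_1,p_j}\psi=h_r(\omega/\delta),\qquad h_r(u)=\int\hat\phi(\tau)e^{\pm i\tau u}\,Y_r(\tau)\psi\,d\tau .
\]
For each $\tau$, the $Y_r(\tau)$ are Fourier coefficients of a product of two fields of norm at most $C\Lambda$, and they do not depend on $p_1$. The Sobolev inequality on unit intervals and Plancherel's theorem give
\[
N^{-1}\sum_{p_1}\|h_r(\omega/\delta)\|^2\le\vartheta\sum_{n\in\ZZ}\sup_{[n,n+1]}\|h_r\|^2\le C\vartheta\int(1+\tau^2)|\hat\phi(\tau)|^2\|Y_r(\tau)\psi\|^2d\tau .
\]
By \eqref{Bessel}, the sum over $r$ is at most $C\vartheta\Lambda^4$. Hence \eqref{three} is at most $C\Lambda^5(\delta/\eta)\|w\|_\flat^2$.
\end{proof}

\section{Proof of the Normal Form}\label{sec:nf}
\begin{proof}[Proof of Theorem~\ref{thm:NF}]
For a large absolute constant $a_0$, let $\lambda_0=L$ and $\lambda_{j+1}=\lambda_j^{a_0}$. We set
\[
M=\lambda_1,\quad\Lambda=\lambda_2,\quad\eta=\lambda_3^{-1},\quad\eta'=\lambda_4^{-1},\quad\delta=\lambda_5^{-1},\quad K=\lambda_6,
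\]
and assume $N\ge\lambda_7$. We call an operator \emph{negligible} if its expectation is bounded by $C\lambda_j^C\lambda_{j+1}^{-c}\|\psi\|_+^2$ for some $j$, with $C,c$ independent of $a_0$. For large $a_0$, the prefactor is at most $CL^{-3}$. By linearity it suffices to treat one of the $O(L^2)$ summands $b=e_\xi(x)g(p)E_{ss'}$, where $|\xi|\le L\eps$, $g$ is scalar and $E_{ss'}$ is a matrix unit.

\textbf{Step 1: The commutator.} We have $\frac i\eps[\frac12\hat p^{\,2},e_\xi g(\hat p)]=\frac i\eps e_\xi(\xi\cdot\hat p+\xi^2/2)g(\hat p)$. By \eqref{comp}, $\frac i\eps[H^0,\Gamma(\Op b)]-F(p\cdot\nabla_xb)$ is negligible. By Lemma~\ref{lem:comm}(a), so is $\frac i\eps[V_M^>,\Gamma(\Op b)]$. Finally,
\begin{equation}\label{main}
\frac i\eps[V_M^<,\Gamma(\Op b)]=W\big(\phi(q/M)\beta\big),\qquad\beta(q,p)=\frac i{2\pi}\,\frac{g(p)-g(p+q)}{|q|},
\end{equation}
with $\beta(0,p)=0$. Here the spins are $(s,s'',s'',s')$, and a sum over $s''$ is understood. Note that $\beta=-\frac i{2\pi}\hat q\cdot\int_0^1\nabla g(p+\tau q)\,d\tau$. We abbreviate
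\[
\chi(q)=\phi\Big(\frac q{K\eps}\Big)^2,\qquad\tilde\chi(q)=\phi\Big(\frac q{K\eps}\Big)\phi\Big(\frac{q+\xi}{K\eps}\Big),
\]
so that $|\chi-\tilde\chi|\le CL/K$.

\textbf{Step 2: The direct term.} Up to a reordering error $O(K^C/N)$,
\[
W(\chi\beta)=\sum_{q\ne0}\chi(q)\,\Gamma\big(e_{q+\xi}\beta(q,\hat p)E_{ss'}\big)\Gamma(e_{-q}).
\]
The sum has $O(K^2)$ terms. Replacing $\beta$ by $-\frac i{2\pi}\hat q\cdot\nabla g$ costs $O(K^C\eps)$. Replacing $\chi$ by $\tilde\chi$ then costs $O(L^C/K)\|\psi\|_+$, by Cauchy-Schwarz, \eqref{Bessel} and \eqref{densb}. By \eqref{comp}, we arrive with a further error $O(K^C\sqrt\eps)$ at
\[
-\frac i{2\pi}\sum_{q\ne0}\tilde\chi(q)\,\hat q\cdot F(e_q\nabla_pb)\,F(e_{-q}).
\]
This is the direct part of $Q_b(JF,JF)$.

\textbf{Step 3: Fast partners.} Let $\theta=1-\phi(\cdot/\Lambda)$. We show that the kernel
\[
\big(\phi(q/M)-\chi(q)\big)\beta(q,p)\,\theta(p'-q)\theta(p')
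\]
gives a negligible operator. We can write $(\phi(q/M)-\chi)\beta=\hat q\cdot\tilde\beta$, where $\tilde\beta$ is supported in $|q|\le2M$, $|p|\le3M$, and its Fourier transform has $L^1$ norm at most $M^C$. Expand $\tilde\beta$ into exponentials. It then suffices to treat
\begin{equation}\label{fast}
\sum_{q\ne0}\hat q\,e^{iy\cdot q}\phi(q/2M)\,Y_q\,\Gamma(\theta e_{-q}\theta),
\end{equation}
where $Y_q=(2\pi)^{-2}\int e_q(x)Y(x)\,dx$, and $Y(x)$ is a one-body operator of norm at most $CM^2$ which involves only momenta where $\theta=0$.

We embed $\mathfrak h$ isometrically into $\mathfrak h\oplus\mathfrak h$ by $u\mapsto(\sqrt{1-\theta^2}\,u,\theta u)$. The expectation of \eqref{fast} is unchanged if we let $Y$ act on the first summand and replace $\theta e_{-q}\theta$ by $0\oplus e_{-q}$. The multiplication operators
\[
\varrho(x)=\sum_q\phi(q/2M)\,e_q(x)\,\Gamma(0\oplus e_{-q})
\]
commute with each other and with $Y$. So $\varrho$ is a classical random function, and the expectation of \eqref{fast} is bounded by $CM^2\,\EE\|\mathcal R\varrho\|_{L^1}$, where $\mathcal R$ is the Riesz transform. We have $\EE\|\varrho\|_{L^1}\le C\ev{\Gamma(\theta^2)}\le C\Lambda^{-2}\|\psi\|_+^2$. By \eqref{densb},
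\[
\EE\|\varrho\|_{L^2}^2\le C\sum_{|q|\le4M}\big(\|\Gamma(\theta e_q\theta)\psi\|^2+N^{-1}\big)\le CM^2\|\psi\|_+^2 .
\]
Since $\|\mathcal R\varrho\|_{L^1}\le C\|\varrho\|_{L^{4/3}}\le C\|\varrho\|_{L^1}^{1/2}\|\varrho\|_{L^2}^{1/2}$, the total contribution is $O(M^C/\Lambda)\|\psi\|_+^2$.

What is left of \eqref{main} is the kernel
\[
w=\big(\phi(q/M)-\chi(q)\big)\beta(q,p)\big(1-\theta(p'-q)\theta(p')\big),
\]
which has range $3\Lambda$. Let $w_1=(1-\phi(q/\eta))w$, so that $\|w_1\|_{C^{10}}\le\eta^{-C}$. With $q'=q+p-p'$ we decompose
\begin{equation}\label{split}
w=w_1\chi(q')+w\,\phi(q/\eta)+w_1\big(\phi(q'/\eta')-\chi(q')\big)+w_1\big(1-\phi(q'/\eta')\big).
\end{equation}
Interchanging the two annihilation operators in \eqref{W} gives, for any kernel $w_0$,
\begin{equation}\label{swap}
W(w_0)=-N^{-2}\sum_{q',p,p'}w_0(q'+p'-p,p,p')\,a^*_{p'+q'+\xi,s}a^*_{p-q',s''}a_{p,s'}a_{p',s''}.
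\end{equation}
This is again of the form \eqref{W}, with $q'$ in the role of $q$.

\textbf{Step 4: The exchange term.} Apply \eqref{swap} to $w_0=w_1\chi(q')$. Again there are $O(K^2)$ values of $q'$. We expand the kernel into exponentials in $(p,p')$, so that each term becomes a product of two one-body operators. At a cost $O(K^C\eps)$ we may reorder the operators and replace $w_1(q'+p'-p,p,p')$ by its value at $q'=0$, which is
\[
k(p,p')=\Big(\phi\Big(\frac{p-p'}M\Big)-\phi\Big(\frac{p-p'}\eta\Big)\Big)\frac i{2\pi}\,\frac{g(p)-g(p')}{|p-p'|}.
\]
By \eqref{Bessel}, replacing $\chi$ by $\tilde\chi$ costs $O(\eta^{-C}/K)$. By \eqref{comp}, passing to the Husimi field costs $O(K^C\sqrt\eps)$. With $\hat F(q,p)=(2\pi)^{-2}\int e_q(x)F(x,p)\,dx$, the result is
\begin{multline*}
-\sum_{q'}\tilde\chi(q')\iint k(p,p')\big(\hat F(-q',p)\hat F(q'+\xi,p')\big)_{s's}\,dp\,dp'\\
=-\iint e_\xi(x)k(p,p')\big(JF(x,p)\,JF(x,p')\big)_{s's}\,dp'\,dz .
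\end{multline*}
This is the exchange part of $Q_b(JF,JF)$, except for the two cutoffs in $k$. The entries of $JF(z)$ are bounded operators, uniformly in $z$, $K$ and $N$. So the region $|p-p'|\le2\eta$ contributes $O(L^C\eta^2)$. In the region $|p-p'|\ge M$, one momentum is at most $L$ and the other is at least $M/2$. We have $\int\|JF_{ss'}(x,p)\psi\|^2dx\le C\int\tr m_\psi(x,p)\,dx$ for all spins. So this region contributes at most
\[
L^C\int_{|p|\ge M/2}\frac1{|p|}\Big(\int\tr m_\psi(x,p)\,dx\Big)^{1/2}dp\le CL^CM^{-1}\|\psi\|_+ .
\]

\textbf{Step 5: The corrector.} The second kernel in \eqref{split} satisfies the assumptions of Lemma~\ref{lem:forward} with $B=\Lambda^C$. After \eqref{swap}, so does the third, with $\eta'$ in place of $\eta$ and $B=\eta^{-C}$. Their resonant parts are $O(\Lambda^C\eta)$ and $O(\eta^{-C}\eta')$. The fourth kernel $w_2$ we write as
\[
w_2=w_2\,\phi(\Omega/\delta)+\Omega w',\qquad\|w'\|_\flat\le\delta^{-C}.
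\]
By Lemma~\ref{lem:coll}, its resonant part is $O(\eta'^{-C}\delta^{1/2})$. Thus all resonant parts are negligible.

Let $S_b$ be the sum of $-i\eps W(w')$ over the three kernels $w'$ obtained in this way. In each case $\eps\Lambda^4\|w'\|_\flat\le\delta^{-C}/K$. By \eqref{Omega}, $\frac i\eps[H^0,S_b]$ is the sum of the non-resonant parts. We have therefore shown that
\begin{equation}\label{static}
\frac i\eps[H,\Gamma(\Op b)]-\frac i\eps[H^0,S_b]-F(p\cdot\nabla_xb)-Q_b(JF,JF)
\end{equation}
is a finite sum of negligible operators.

The bound on $\|S_b\|$ follows from \eqref{Wnorm}. The operators $S_b$ and $S_b^*$ change the value of $\Gamma(\hat p^{\,2})$ by at most $C\Lambda^2/N\le1$. Decomposing into spectral subspaces of $\Gamma(\hat p^{\,2})$ of unit width gives the bound in $\|\cdot\|_+$, so (a) holds. By Lemma~\ref{lem:comm}(b), $\frac i\eps[V,S_b]$ is negligible. So \eqref{static} and polarization give (b), and (c) for the Schr\"odinger equation.

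Along the Hartree-Fock flow, $\frac d{dt}\ev Y=\frac i\eps\langle[H^0+\sum_jh_j,Y]\rangle$. For one-body operators $Y$ this equals $\frac i\eps\ev{[H,Y]}$, by Wick's rule. For $Y=S_b$ we use Lemma~\ref{lem:comm}(c). So (c) follows again from \eqref{static}.
\end{proof}

\section{Proof of Results for Arbitrary Initial Data}\label{sec:proofA}
We use the superposition principle \cite[Theorem~7.1]{AT} in the following form. Let $\pi^t$, $t\in[0,T]$, be a weakly continuous family of probability measures on $\RR^{\mathbb N}$, and let $c_j$ be Borel functions with $\int_0^T\!\int|c_j|\,d\pi^t\,dt<\infty$ for every $j$. Assume that $\frac d{dt}\int\Psi\,d\pi^t=\int\sum_jc_j\,\partial_j\Psi\,d\pi^t$ for all smooth cylindrical functions $\Psi$. Then the $\pi^t$ are the marginals of a probability measure on continuous paths which solve $\dot y_j=c_j(y)$, in integral form, for all $j$.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
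By \eqref{apriori}, $\|\psi_N^t\|_+$ is bounded uniformly in $N$ and $t$. Choose Hermitian test functions $b_j$, $j\in\mathbb N$, of finite size, which are dense in $C_c^1$. The map $f\mapsto(f(b_j))_j$ embeds the weakly-$*$ compact set $\mathcal X=\{0\le f\le1\}$ into $\RR^{\mathbb N}$.

Consider finitely many of the $b_j$, say $b_1,\dots,b_n$, with repetitions allowed. Take $L$ large and $Y_j=\Gamma(\Op b_j)-S_{b_j}$. These operators and their adjoints are bounded in $\|\cdot\|$ and $\|\cdot\|_+$, uniformly in $L$ and $N$. Also $\|Y_j-F(b_j)\|\le C/L$ by \eqref{comp}, and the same holds in $\|\cdot\|_+$ by the argument for Theorem~\ref{thm:NF}(a). The Leibniz rule and \eqref{NF} give
\begin{equation}\label{Leib}
\frac d{dt}\ev{Y_1\cdots Y_n}=\sum_{j=1}^n\ev{Y_1\cdots\big(F(p\cdot\nabla_xb_j)+Q_{b_j}(JF,JF)\big)\cdots Y_n}+O(L^{-1}).
\end{equation}

For fixed $K$, the form $Q_b(JF,JF)$ can be approximated by quadratic polynomials in operators $F(g)$, $g\in C_c$, with an arbitrarily small error relative to $\|\cdot\|_+^2$, uniformly in $N$. Indeed, only finitely many Fourier modes in $x$ occur. Momenta above $M$ contribute $O(1/M)$. For the exchange part this was shown in Step~4 above, and for the direct part it follows from $\|\Gamma(A)\psi\|\le\|A_1\psi\|$. On bounded sets of momenta we approximate the exchange kernel in $L^1$ by sums of products. The same polynomials approximate $Q_b(Jf,Jf)$, relative to $1+f(|p|^2)$.

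In particular, the right-hand side of \eqref{Leib} is bounded for fixed $L$. So the functions $t\mapsto\ev{F(b_1)\cdots F(b_n)}$ are asymptotically equicontinuous. Along a subsequence they all converge, uniformly in $t$. Since $\|F(b)\|\le\|b\|_\infty$, the convergence extends to all test functions in $C_c$.

We have $\|[F(b),F(b')]\|\le C/N$, and $0\le F(b)\le\int\tr b\,dz$ for $b\ge0$. So for each $t$ the limits define a positive functional on a commutative algebra. In its GNS representation, the generators are commuting bounded operators which obey the same inequalities. Their joint spectral measure is a probability measure $\pi^t$ on $\mathcal X$, whose moments are the limits in \eqref{moments}; compare \cite{FLS}. It depends continuously on $t$, and $\int f(|p|^2)\,d\pi^t\le C$ by monotone convergence.

To pass to the limit in \eqref{Leib} we replace the remaining factors $Y_j$ by $F(b_j)$. This costs $O(L^{-1})$, because
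\begin{equation}\label{Qform}
|\ev{Q_b(JF,JF)}|\le C_b\|\psi\|_+^2\qquad\text{uniformly in }K .
\end{equation}
For the direct part, \eqref{Qform} follows from the $L^2$ bound on the Riesz transform and \eqref{densa}. For the exchange part it follows as in Step~4. Letting $N\to\infty$, we obtain for every monomial $\Psi$ in the $f(b_j)$
\[
\int\Psi\,d\pi^t-\int\Psi\,d\pi^0=\int_0^t\!\!\int\sum_j\partial_j\Psi\,\Big(f(p\cdot\nabla_xb_j)+Q_{b_j}(Jf,Jf)\Big)d\pi^\tau d\tau+O(L^{-1}).
\]
Now let $L\to\infty$. If $f(|p|^2)<\infty$, then $\|Jf-f\|_*\to0$. By \eqref{Qbound} and dominated convergence, $J$ and the error term disappear. The identity extends from polynomials to smooth cylindrical functions, since the coordinates are bounded on $\mathcal X$.

The superposition principle now provides $\mathbb P$. Almost every path stays in $\mathcal X$, satisfies $\int_0^Tf^t(|p|^2)\,dt<\infty$, and solves \eqref{weak} for all $b_j$. By \eqref{Qbound}, it solves \eqref{weak} for all $b\in C_c^1$.
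\end{proof}

\section{Proof of Results Near a Fermi Sea}\label{sec:proofB}
In this section $f$ is a regular Fermi sea, and we use the notation of Section~\ref{sec:relen}. Constants may depend on $f$, $T$ and a bound for $\|\psi\|_+$. We write $A\approx A'$ if $|A-A'|\le CN^{-c}$.

\subsection{Static Estimates}
\begin{lemma}\label{lem:reg}
Uniformly in $t$ and $x$,
\begin{equation}\label{Holder}
\int|f(x+y,p+q)-f(x,p)|\,dp\le C(|y|+|q|)^{1/2}.
\end{equation}
The functions $\nabla\Phi$, $\partial_t\Phi$ and $X_f$ are bounded and H\"older continuous of order $1/4$ in $(x,p)$, uniformly in $t$. Moreover, $f$ is a weak solution and $E(f^t)$ is constant.
\end{lemma}

\begin{proof}
Perturbation theory for spectral projections gives $|f(z)-f(z')|\le C\min(1,|z-z'|/\gap(z))$. Together with Definition~\ref{def:regular}(ii) this implies \eqref{Holder}. The bounds on $X_f$ follow from $\int|g(p')||p-p'|^{-1}dp'\le C\|g\|_\infty^{1/2}\|g\|_{L^1}^{1/2}$.

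Since $\cL$ is a derivation, it annihilates all polynomials in $\kappa$. Taking locally bounded pointwise limits, we get $\cL f=0$ in the sense of distributions. In particular $\partial_t\rho_f=-\nabla\cdot j$, where $j=(2\pi)^{-2}\int p\tr f\,dp$. So $\nabla\Phi$ and $\partial_t\Phi$ are Riesz transforms of the $C^{1/2}$ functions $\rho_f$ and $j$. Finally, the kinetic and the potential part of $E(f)$ have time derivatives $-\int j\cdot\nabla\Phi\,dx$ and $\int j\cdot\nabla\Phi\,dx$.
\end{proof}

In particular, the function $b$ from \eqref{defb} is Lipschitz in $(t,x,p)$.

\begin{proof}[Proof of Lemma~\ref{lem:coer}]
By \eqref{densc}, $N^{-1}\ev{V_1^>}=O(\eps)$. The function $v_1^<$ is positive definite, and $v_1^<(0)\le C/\eps$. Completing the square and using $\|v_1^>*\rho_f\|_\infty\le C\eps$, we find
\[
N^{-1}\ev V\ge\ev{\Gamma(\Phi)}-\tfrac12\int\rho_f\Phi\,dx-C\eps .
\]
By \eqref{comp}, applied to a mollification of $\Phi$, we have $\ev{\Gamma(\frac12\hat p^{\,2}+\Phi)}\approx m(\frac12|p|^2+\Phi)$. Hence
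\[
\cE+CN^{-c}\ge(m-f)(\tilde\kappa)=\int\tr\Big(|\tilde\kappa|\big((1-f)m(1-f)+f(1-m)f\big)\Big)dz\ge D .
\]

By Definition~\ref{def:regular}(ii), $\int\nu\,dz\le Cs+CD/s$ for $0<s\le1$. Since $D\le C$, this gives $\int\nu\,dz\le C\sqrt D$. We have $\tr(m-f)^2\le\nu$ everywhere, and $\tr|m-f|=\nu$ for $|p|\ge R$. This proves \eqref{coer}.

For \eqref{trace}, let $\gamma=N\gamma_1^\psi$. Both $\gamma$ and $\Toe(f)$ lie between $0$ and $1$, so
\[
\|\gamma-\Toe(f)\|_\HS^2\le\tr\gamma+\tr\Toe(f)-2\tr\big(\gamma\Toe(f)\big)=N\int\nu\,dz\le CN\|m-f\|_{L^1}.
\]
The same holds for $\psi'$. By \cite[Lemma~3.2]{PP}, whose proof applies to any one-particle space, $\|\gamma_1^\psi-\gamma_1^{\psi'}\|_{\tr}^2\le8\sqrt N\|\gamma_1^\psi-\gamma_1^{\psi'}\|_\HS$ whenever $\psi'$ is a Slater determinant. This gives \eqref{trace}.
\end{proof}

The next lemma shows that $D$, although it is a one-body quantity, controls the fluctuations of the averaged field.

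\begin{lemma}\label{lem:fluct}
Let $G=J(F-f)$. Let $\tilde b$ be bounded, Lipschitz and compactly supported. Then for $0<s\le\frac12$,
\begin{equation}
|\ev{Q_{\tilde b}(G,G)}|\le C\big(s^2+D\log(1/s)+K^2\eps\big).
\end{equation}
The constant depends on $\tilde b$ only through its support and its Lipschitz norm.
\end{lemma}

\begin{proof}
We also write $J$ for the convolution kernel, so that $\|J\|_{L^1}\le C$ and $\|J\|_\infty\le CK^2$. We claim that for every matrix $g$ of norm at most one,
\begin{equation}\label{point}
\|\tr(gG(z))\psi\|\le C\big(|J|*\sqrt\nu\big)(z)+CK\sqrt\eps\ \one(|p|\le R),
\end{equation}
where the convolution is in $x$. At each point of phase space, decompose $g=g(1-f)+fgf+(1-f)gf$ and work in an eigenbasis of $f$. Then $\tr(g(1-f)F)$ is a sum of terms $a^*a$ in which $a$ annihilates a mode that is empty in $f$. Also, $\tr(fgf(F-f))$ is a sum of terms $aa^*$ in which $a^*$ creates a mode that is occupied in $f$. Applied to $\psi$, both have norm at most $C\sqrt\nu$.

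After convolution with $J$, the third part gives $\sum_jA_j$, where
\[
A=\int J(x-y)\,|u_{y,p}\rangle\langle u_{y,p}|\otimes\big((1-f)gf\big)(y,p)\,dy .
\]
The adjoint of this operator is of the first type, and
\[
\Big\|\sum_jA_j\psi\Big\|^2=\Big\|\sum_jA_j^*\psi\Big\|^2+\Big\langle\sum_j[A^*,A]_j\Big\rangle\le\Big\|\sum_jA_j^*\psi\Big\|^2+\|A\|_\HS^2 .
\]
By Parseval's identity, $\int|\ev{u_{0,p},u_{y,p}}|^2dy\le C(\eps/\sigma)^2\le C\eps$. Hence $\|A\|_\HS^2\le CK^2\eps$. Since $A=0$ for $|p|>R$, \eqref{point} follows.

Let $U(x)=\int(1+|p|)^{-1}\max_{s_1,s_2}\|G_{s_1s_2}(x,p)\psi\|\,dp$. We split the $p$-integral of $\sqrt\nu$ according to whether $\gap\le s$. Definition~\ref{def:regular}(ii) and the bound $\gap\ge c|p|^2$ for $|p|\ge R$ give
\[
\Big(\int\frac{\sqrt\nu\,dp}{1+|p|}\Big)^2\le Cs^2+2\int_{\gap>s}\frac{dp}{(1+|p|)^2\gap}\int\gap\,\nu\,dp\le Cs^2+C\log(1/s)\int\gap\,\nu\,dp .
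\]
So $\|U\|_{L^2}^2\le C(s^2+D\log(1/s)+K^2\eps)$ by \eqref{point}. The exchange kernel in \eqref{Q} is bounded by $C(1+|p|)^{-1}(1+|p'|)^{-1}$. Hence the exchange part is at most $C\|U\|_{L^2}^2$. The Riesz transform is bounded on Hilbert space valued $L^2$, so the direct part is at most $C\|U\|_{L^2}\|\rho_G\psi\|_{L^2}$. Splitting $\rho_G$ at $|p|=R$ and using \eqref{densa}, we get $\|\rho_G\psi\|_{L^2}^2\le C\|U\|_{L^2}^2+CD$.
\end{proof}

\subsection{The Time Derivative of the Relative Energy}
\begin{proof}[Proof of Theorem~\ref{thm:B}]
We prove \eqref{B1} simultaneously for solutions of \eqref{Schr} and for $\psi^t=\bigwedge\varphi_j^t$. Then \eqref{B2} follows from \eqref{trace}. We may assume that $N$ is large and $\Delta(\psi^0)\le1$, so that $\|\psi^t\|_+\le C$ by \eqref{apriori}.

Let $L=N^{1/a'}$, $K=L^a$ and $\mu=L^{-1/20}$. Let $b_\mu$ be the mollification of $b$ at scale $\mu$, using the Fourier cutoff $\phi(\mu k)$ in $x$ and a compactly supported mollifier in $p$. Then $b_\mu$ and $\partial_tb_\mu$ are of size $L$, and $b_\mu$ is uniformly Lipschitz with $|b_\mu-b|\le C\mu$. We write $Q=Q_{b_\mu}$ and $g=m_{\psi^t}-f^t$. Note that $\|g\|_*\le C$.

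The first two terms of \eqref{defE} are constant in time. We apply \eqref{NFt} to $b_\mu$, using that $\partial_tS_{b_\mu}=S_{\partial_tb_\mu}$ has norm $O(1/L)$. With \eqref{comp} and \eqref{weak} we get
\begin{equation}\label{dE}
\cE(t)-\cE(0)\approx\int_0^t\Big(g(\partial_tb_\mu+p\cdot\nabla_xb_\mu)+\ev{Q(JF,JF)}-Q(f,f)\Big)d\tau .
\end{equation}
By bilinearity,
\[
\ev{Q(JF,JF)}=Q(Jf,Jf)+Q(Jf,Jg)+Q(Jg,Jf)+\ev{Q(G,G)} .
\]
In the first three terms we can drop $J$. Indeed, let $\mathsf t_y$ denote translation in $x$, and let $h$ be $f$ or $g$. Then $Q_{b_\mu}(\mathsf t_yf,\mathsf t_{y'}h)=Q_{\mathsf t_{-y'}b_\mu}(\mathsf t_{y-y'}f,h)$. By \eqref{Qbound} and \eqref{Holder}, this differs from $Q(f,h)$ by at most $C(|y'|/\mu+|y-y'|^{1/2})$. Integration against $J(y)J(y')$ gives an error $O(N^{-c})$. The other order of the arguments is treated in the same way.

So the integrand in \eqref{dE} is $\approx(I)+(II)$, where
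\[
(I)=g(\partial_tb_\mu+p\cdot\nabla_xb_\mu)+Q(f,g)+Q(g,f),\qquad(II)=\ev{Q(G,G)} .
\]

\textbf{Term $(I)$.} The exchange parts of $Q(f,g)$ and $Q(g,f)$ add up to $i\int\tr b_\mu([X_f,g]+[X_g,f])\,dz$. Therefore
\begin{equation}\label{I}
(I)=g(\cL b_\mu)+i\int\tr\big(X_g[f,b_\mu]\big)dz-\int\tr(f\nabla_pb_\mu)\cdot(\nabla v*\rho_g)\,dz .
\end{equation}
The second summand is $O(\mu)$, since $[f,b]=0$ and $\int_{|p|\le R}|X_g|\,dz\le C$.

In the third summand we can replace $b_\mu$ by $b$. To see this, mollify $f$ in $p$ at scale $\mu^{2/3}$, integrate by parts in the smooth part and use \eqref{Holder} for the rest. This gives $\int\tr(f\nabla_p(b_\mu-b))\,dp=O(\mu^{1/3})$ uniformly in $x$. Next,
\[
\int\tr(f\nabla_p\kappa)\,dp=\int\nabla_p\tr\min(\kappa,0)\,dp=0,
\]
so $(2\pi)^{-2}\int\tr(f\nabla_pb)\,dp=-j$. The third summand is thus
\[
\approx\int j\cdot(\nabla v*\rho_g)\,dx=g(\partial_t\Phi).
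\]

Hence $(I)\approx g(\cL b_\mu+\partial_t\Phi)$. For $|p|\le2R$ we have $\cL b=\cL\kappa-\cL(\frac12|p|^2+\Phi)=-\partial_t\Phi$. The coefficients of $\cL$ are H\"older continuous and $b$ is Lipschitz. So $\cL b_\mu+\partial_t\Phi$ is $O(\mu^{1/4})$ for $|p|\le R$, and it is bounded elsewhere. We conclude that
\[
|(I)|\le CN^{-c}+C\int_{|p|>R}\tr m_{\psi^t}\,dz\le CN^{-c}+CD .
\]

\textbf{Term $(II)$ and conclusion.} By \eqref{coer}, the function $y(t)=\cE(t)+CN^{-c}$ is positive and dominates $D$, for suitable constants. We apply Lemma~\ref{lem:fluct} with $s^2=\min(y,\frac14)$ and note that $K^2\eps\approx0$. Since $\cE(0)\le C\Delta(\psi^0)$, we obtain
\[
y(t)\le C\big(\Delta(\psi^0)+N^{-c}\big)+C\int_0^ty(\tau)\log\Big(e+\frac1{y(\tau)}\Big)d\tau .
\]
Osgood's version of the Gronwall lemma gives $y(t)\le C(\Delta(\psi^0)+N^{-c})^{\exp(-Ct)}$. Now \eqref{B1} follows from \eqref{coer}.
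\end{proof}

\section{Construction of Fermi Seas and Failure of the Hartree Equations}\label{sec:proofC}
\begin{proof}[Proof of Proposition~\ref{pro:exist}]
(a) We look for $\kappa=\sum_\pm\kappa_\pm\frac12(1\pm\nn\cdot\vec\tau)$. Let $D_t=\partial_t+p\cdot\nabla_x-\nabla\Phi\cdot\nabla_p$ and $\varsigma=\one(\kappa_+<0)-\one(\kappa_-<0)$. Then $\cL\kappa=0$ follows from
\begin{equation}\label{system}
D_t\kappa_\pm=0,\qquad D_t\nn=\mathcal N[\nn]:=\frac1{2\pi}\int\varsigma(x,p')\,\frac{\nn(x,p)\times\nn(x,p')}{|p-p'|}\,dp' .
\end{equation}
The density $\rho_f=(2\pi)^{-2}\sum_\pm|\{p:\kappa_\pm<0\}|$ does not depend on $\nn$. So we can solve the first equation on its own.

Let $\mathcal B$ be the closed convex set of $\rho\in C([0,T]\times\TT^2)$ with $\sup_t\|\rho^t\|_{C^{1,1/2}}\le A$. For $\rho\in\mathcal B$, the field $\nabla v*\rho$ is bounded by $CA$ in $C^{1,1/2}$. Its characteristic flow and the inverse flow differ from the identity by $O_A(T)$ in $C^{1,1/2}$ on bounded sets. Transport $\kappa_\pm^0$ along this flow. For $T$ small depending on $A$, the functions $\kappa_\pm^t$ are locally bounded in $C^{1,1/2}$ and satisfy $|\nabla_p\kappa_\pm^t|\ge c$ near their zero sets, with constants that depend only on the data.

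By the implicit function theorem, the zero sets are locally $C^{1,1/2}$ graphs over $(x,p_1)$ or $(x,p_2)$. So the new density is bounded in $C^{1,1/2}$ by a constant $A_0$ that depends only on the data, and it is uniformly Lipschitz in $t$. With $A=A_0$ we have defined a compact map from $\mathcal B$ to itself. It is continuous, since by interpolation uniform convergence in $\mathcal B$ implies uniform convergence of the fields. Schauder's theorem gives a fixed point, and conditions (i) and (ii) of Definition~\ref{def:regular} hold. If $\kappa_\pm^0$ do not depend on $x$, then $\Phi=0$ and $\kappa_\pm^t=\kappa_\pm^0$ is a solution for all times.

We turn to the second equation. The map $\mathcal N$ is quadratic and bounded on $L^\infty$. We have
\[
|\nn(x,p)\times\nn(x,p')|\le\|\nn\|_\infty\operatorname{Lip}(\nn)|p-p'|,\qquad\int|\varsigma(x,p)-\varsigma(y,p)|\,dp\le C|x-y| .
\]
These bounds give $\operatorname{Lip}(\mathcal N[\nn])\le C\|\nn\|_\infty\operatorname{Lip}(\nn)$, both in $p$ and in $x$. So the Picard iteration along the characteristics converges uniformly, with bounded Lipschitz constants, on a time interval that depends only on $\|\nn\|_\infty$. Since $|\nn|=1$ is preserved, the solution extends to $[0,T]$.

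(b) Let $\omega=\Toe(f^0)$. Then $0\le\omega\le1$ and $\tr\omega=N$, and the range of $\omega$ contains only momenta $|p|\le C$. By \eqref{Holder}, $f^0$ is within $C\mu^{1/2}$ in $L^1$ of its mollification at scale $\mu$. We apply \eqref{comp} and the bound stated after it to this mollification, with $\mu$ a small power of $\eps$. This shows that the Husimi function $m_\omega$ of $\omega$ and the density of $\omega/N$ are within $CN^{-c}$ in $L^1$ of $f^0$ and $\rho_{f^0}$.

Let $P$ project onto eigenvectors for the $N$ largest eigenvalues of $\omega$, and let $\psi_N^0$ be the corresponding Slater determinant. Then $\tr P\omega\ge\tr\omega^2$, so
\[
\|P-\omega\|_{\tr}=2(N-\tr P\omega)\le2\tr\omega(1-\omega)=2N\int\tr f^0(1-m_\omega)\,dz\le CN^{1-c}.
\]
Hence $\|m_{\psi_N^0}-f^0\|_{L^1}\le CN^{-c}$. The momenta in $P$ are bounded, and so is the density of $P/N$. Thus the kinetic and the direct energy per particle converge with an algebraic rate. The exchange energy is non-positive, since $\hat v\ge0$. This proves (b).
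\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fail}]
In \eqref{data}, take $\kappa_\pm^0=|p|^2-r_\pm^2$ with $0<r_-<r_+$ and $\pi(r_-^2+r_+^2)=1$, and
\[
\nn^0(p)=\frac{(p_1,p_2,1)}{\sqrt{1+|p|^2}}.
\]
The regular Fermi sea exists for all times. Let $\psi_N^0$ be the determinant constructed above. The first claim then follows from Theorem~\ref{thm:B}.

Since $\Toe(f^0)$ is a function of $\hat p$, we can choose the orbitals to be plane waves with constant spinors. Their density is constant, so the Hartree evolution only multiplies them by phases. Hence, by \eqref{B1},
\[
\Big\|\gamma_1^{\psi_N^t}-\gamma_1^{\bigwedge\tilde\varphi_j^t}\Big\|_{\tr}=\big\|\gamma_1^{\psi_N^t}-\gamma_1^{\psi_N^0}\big\|_{\tr}\ge c\,\|m_{\psi_N^t}-m_{\psi_N^0}\|_{L^1}\longrightarrow c\,\|f^t-f^0\|_{L^1}.
\]
On the annulus $r_-<|p|<r_+$ we have $f^t=\frac12(1+\nn^t\cdot\vec\tau)$, and $\nn^t=\nn^0+t\,\mathcal N[\nn^0]+O(t^2)$ uniformly. Up to a rotation and a positive factor, the first two components of $\mathcal N[\nn^0](p)$ are the gradient of
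\[
p\mapsto\int_{r_-<|p'|<r_+}\frac{|p-p'|}{\sqrt{1+|p'|^2}}\,dp' .
\]
This function is radial and strictly convex, so its gradient vanishes only at $p=0$. Therefore $\|f^t-f^0\|_{L^1}\ge ct$ for small $t$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AT} L.~Ambrosio and D.~Trevisan. Well-posedness of Lagrangian flows and continuity equations in metric measure spaces. \emph{Anal. PDE} 7 (2014).
\bibitem{AM} A.~Ashrafi and D.~L.~Maslov. Chiral spin waves in Fermi liquids with spin-orbit coupling. arXiv:1209.1647.
\bibitem{BBPPT} V.~Bach, S.~Breteaux, S.~Petrat, P.~Pickl and T.~Tzaneteas. Kinetic energy estimates for the accuracy of the time-dependent Hartree-Fock approximation with Coulomb interaction. \emph{J. Math. Pures Appl.} 105 (2016).
\bibitem{Bell} J.~S.~Bell. On a conjecture of C.~N.~Yang. \emph{Phys. Lett.} 2 (1962).
\bibitem{BJPSS} N.~Benedikter, V.~Jak\v{s}i\'c, M.~Porta, C.~Saffirio and B.~Schlein. Mean-field evolution of fermionic mixed states. \emph{Comm. Pure Appl. Math.} 69 (2016).
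\bibitem{BPS} N.~Benedikter, M.~Porta and B.~Schlein. Mean-field evolution of fermionic systems. \emph{Commun. Math. Phys.} 331 (2014).
\bibitem{Brenier} Y.~Brenier. Convergence of the Vlasov-Poisson system to the incompressible Euler equations. \emph{Comm. Partial Differential Equations} 25 (2000).
\bibitem{CS} L.~Chen and S.~Stegm\"uller. From many-body Schr\"odinger dynamics to magnetic Vlasov equation. arXiv:2611.10583.
\bibitem{CLS} J.~J.~Chong, L.~Lafleche and C.~Saffirio. From many-body quantum dynamics to the Hartree-Fock and Vlasov equations with singular potentials. arXiv:2103.10946.
\bibitem{Chr} M.~R.~Christiansen. Hilbert-Schmidt estimates for fermionic 2-body operators. arXiv:2305.00834.
\bibitem{CHN} M.~R.~Christiansen, C.~Hainzl and P.~T.~Nam. The Gell-Mann--Brueckner formula for the correlation energy of the electron gas: a rigorous upper bound in the mean-field regime. \emph{Commun. Math. Phys.} 401 (2023).
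\bibitem{DPU} I.~D'Amico, F.~Perez and C.~A.~Ullrich. Chirality and intrinsic dissipation of spin modes in two-dimensional electron liquids. arXiv:1808.05266.
\bibitem{EESY} A.~Elgart, L.~Erd\H{o}s, B.~Schlein and H.-T.~Yau. Nonlinear Hartree equation as the mean field limit of weakly coupled fermions. \emph{J. Math. Pures Appl.} 83 (2004).
\bibitem{FLS} S.~Fournais, M.~Lewin and J.~P.~Solovej. The semi-classical limit of large fermionic systems. \emph{Calc. Var. Partial Differential Equations} 57 (2018).
\bibitem{FPS} L.~Fresta, M.~Porta and B.~Schlein. Effective dynamics of extended Fermi gases in the high-density regime. \emph{Commun. Math. Phys.} 401 (2023).
\bibitem{GLPS} F.~Golse, P.-L.~Lions, B.~Perthame and R.~Sentis. Regularity of the moments of the solution of a transport equation. \emph{J. Funct. Anal.} 76 (1988).
\bibitem{HMP} D.~V.~Hoang, D.~Mitrouskas and P.~Pickl. Derivation of the time-dependent Hartree equations for strongly interacting dense fermionic systems. arXiv:2507.12390.
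\bibitem{Landau} L.~D.~Landau. The theory of a Fermi liquid. \emph{Sov. Phys. JETP} 3 (1957).
\bibitem{LR} O.~E.~Lanford and D.~W.~Robinson. Approach to equilibrium of free quantum systems. \emph{Commun. Math. Phys.} 24 (1972).
\bibitem{LewinSabin} M.~Lewin and J.~Sabin. The Hartree equation for infinitely many particles. I. Well-posedness theory. \emph{Commun. Math. Phys.} 334 (2015).
\bibitem{LiebSeiringer} E.~H.~Lieb and R.~Seiringer. \emph{The Stability of Matter in Quantum Mechanics}. Cambridge University Press, 2010.
\bibitem{LSY} E.~H.~Lieb, J.~P.~Solovej and J.~Yngvason. Ground states of large quantum dots in magnetic fields. \emph{Phys. Rev. B} 51 (1995).
\bibitem{NS} H.~Narnhofer and G.~L.~Sewell. Vlasov hydrodynamics of a quantum mechanical model. \emph{Commun. Math. Phys.} 79 (1981).
\bibitem{PP} S.~Petrat and P.~Pickl. A new method and a new scaling for deriving fermionic mean-field dynamics. \emph{Math. Phys. Anal. Geom.} 19 (2016); arXiv:1409.0480.
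\bibitem{PRSS} M.~Porta, S.~Rademacher, C.~Saffirio and B.~Schlein. Mean field evolution of fermions with Coulomb interaction. \emph{J. Stat. Phys.} 166 (2017).
\bibitem{Serfaty} S.~Serfaty. Mean field limit for Coulomb-type flows. With an appendix by M.~Duerinckx and S.~Serfaty. \emph{Duke Math. J.} 169 (2020).
\bibitem{Silin} V.~P.~Silin. Oscillations of a Fermi liquid in a magnetic field. \emph{Sov. Phys. JETP} 6 (1958).
\bibitem{Spohn} H.~Spohn. On the Vlasov hierarchy. \emph{Math. Methods Appl. Sci.} 3 (1981).
\bibitem{Yau} H.-T.~Yau. Relative entropy and hydrodynamics of Ginzburg-Landau models. \emph{Lett. Math. Phys.} 22 (1991).
\end{thebibliography}

\end{document}
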